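# Shrinking targets in one base and digits in another: the Bugeaud–Durand bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bugeaud and Durand conjectured that the points $x$ of the middle-third Cantor set with $\|2^nx\|<2^{-\tau n}$ infinitely often form a set of dimension $\frac{\log 2}{\log 3}+\frac1{1+\tau}-1$. We prove the conjectured upper bound for $\tau<0.4133\ldots$. It holds for all moving targets and is attained for some. For sets defined by digit frequencies we prove the corresponding equality for every target. The results extend, for small $\tau$, to any two multiplicatively independent bases. The proof combines the Subspace Theorem with hypercontractivity.

## 1. Introduction

Write $\|\cdot\|$ for the distance to $\mathbb Z$ and $\dim$ for Hausdorff dimension. For an integer $a\ge2$, a real $\tau>0$ and a real sequence $\mathbf y=(y_n)$, put
$$W_a(\tau,\mathbf y)=\{x\in[0,1]:\ \|a^nx-y_n\|<a^{-\tau n}\text{ for infinitely many }n\}.$$
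This set has dimension $1/(1+\tau)$. Coons, Hussain and Wang [CHW] completed the metric theory of shrinking targets on the interval, for every $\beta$-transformation. They asked what distribution of the preimages of the target is needed for such results in general.

The problem is much harder when $x$ is restricted by its digits in another base. Let $K$ be the middle-third Cantor set and $\gamma=\log2/\log3$. Motivated by a question of Mahler, Levesley, Salp and Velani [LSV] proved $\dim(K\cap W_3(\tau,\mathbf 0))=\gamma/(1+\tau)$. For $a$ not a power of $3$, Bugeaud and Durand [BD, Conjecture 2 in the arXiv version] conjectured that codimensions add:
$$\dim (K\cap W_a(\tau,\mathbf 0))=\gamma+\frac1{1+\tau}-1\qquad\Big(0<\tau\le\frac{\gamma}{1-\gamma}\Big).\tag{1}$$
Li, Li and Wu [LLW] made a similar conjecture for other missing-digit sets.

**Previous results.** An elementary covering gives the upper bound $\gamma/(1+\tau)$. To my knowledge, for $a=2$ this has not been improved for any $\tau>0$. The evidence in [BD] concerns random models and almost every translate of $K$.

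Work on $K$ itself has concerned the Cantor measure and targets of polynomial size. After [ACY, Bak, ABCY, DLWW, Ban], Chow and Yu [CY] recently proved Velani's conjecture: for non-increasing $\psi$, the set where $\|2^nx\|<\psi(n)$ infinitely often has Cantor measure $0$ or $1$ according as $\sum\psi(n)$ converges or diverges. Their key estimate is an average over $n$, for frequencies $t2^n$ with $t$ polynomial in $n$. The covering problem behind (1) involves every large $n$ and exponentially many frequencies.

For approximation by *all* rationals, He and Liao [HL] proved the analogous dimension formula near the critical exponent. Their method averages over all denominators.

**New results.**

**Theorem A.** *Suppose that $a\geq2$ is not a power of $3$. There is $\tau_0>0$ such that the following hold for $0<\tau<\tau_0$.*

1. *For every $\mathbf y$, $\ \dim(K\cap W_a(\tau,\mathbf y))\le\gamma+\frac1{1+\tau}-1$.*
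2. *Equality holds for some $\mathbf y$.*
3. *Equality holds for every $\mathbf y$ if $K$ is replaced by the set of numbers whose ternary digits $0,1,2$ have frequencies $\frac12,0,\frac12$.*

*If $3\nmid a$, one may take $\tau_0=\log(3/2)/\log(8/3)=0.4133\ldots$.*

For $a=2$ and $\tau<\tau_0$, the proof gives the predicted power saving over the trivial count $O(2^{\gamma n})$:
$$\#\{u\in\mathbb Z:\operatorname{dist}(u/2^n,K)<2^{-(1+\tau)n}\}\le 2^{(\gamma-(1-\gamma)\tau+o(1))n}.$$
Part 1 is a shrinking-target analogue of Furstenberg's intersection conjecture, proved by Shmerkin [Sh] and Wu [Wu]. That theorem concerns closed invariant sets, whereas $W_a(\tau,\mathbf y)$ is dense.

Theorem A is a special case of a general result. Let $p=(p_0,\dots,p_{b-1})$ be a probability vector with at least two nonzero entries, and let $h=-\sum p_d\log_bp_d$. Let $\mu_p$ be the law of $\sum_{j\ge1}X_jb^{-j}$, where the $X_j$ are independent with law $p$. Let $E_b(p)$ be the set of numbers in $[0,1]$ whose base-$b$ digits have frequencies $p$; it has dimension $h$. For $D\subset\{0,\dots,b-1\}$, let $K_{b,D}$ be the set of numbers $\sum_{j\geq1}x_jb^{-j}$ with all $x_j\in D$.

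**Theorem B.** *Let $a,b\ge2$ be multiplicatively independent integers. There is $\tau_0=\tau_0(a,b,p)>0$ such that the following hold for $0<\tau<\tau_0$, with $\kappa=\tau/(1+\tau)$.*

1. *$\sup_y\mu_p\{x:\|a^nx-y\|<a^{-\tau n}\}\le a^{-\tau n+o(n)}$ as $n\to\infty$.*
2. *For every $\mathbf y$, $\ \dim(E_b(p)\cap W_a(\tau,\mathbf y))=h-\kappa$.*
3. *If $p$ is uniform on $D$, then $\max_{\mathbf y}\dim(K_{b,D}\cap W_a(\tau,\mathbf y))=\dim K_{b,D}-\kappa$.*

I do not prove all of (1). The range $\tau>\tau_0$ remains open, as does the lower bound on $K$ itself for the prescribed target $\mathbf y=\mathbf 0$. For prescribed targets on $K$ itself, the next theorem comes within a factor $(\log n)^2$ of the exponential rate.

**Theorem C.** *Let $a,b\ge2$ be coprime and $|D|\ge2$. There is $c>0$ such that, for every $\mathbf y$, the set of $x\in K_{b,D}$ with*
$$\|a^nx-y_n\|<\exp\big(-cn/(\log n)^2\big)\quad\text{for infinitely many }n$$
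*has the same dimension as $K_{b,D}$.*

**Method.** Cut the digit positions into a large but fixed number of long blocks. The Subspace Theorem shows that $a^nx \bmod 1$ is well spread if the digits of $x$ are uniformly random on enough blocks, whichever blocks these are. Hypercontractivity then compares restricted digits on all blocks with uniform digits on a random set of blocks. This comparison is modelled on Samorodnitsky's inequality between noise and erasures [Sa].

Throughout, $\mathbb T=\mathbb R/\mathbb Z$ and $e(x)=e^{2\pi ix}$. Intervals of digit positions are intervals of integers, and $X_I=\sum_{j\in I}X_jb^{-j}$.

## 2. Comparing restricted and uniform digits

Write $X_j=d_0+gX_j'$, where $d_0=\min\operatorname{supp}p$ and $g$ is the greatest common divisor of the differences of elements of $\operatorname{supp}p$. Put $\varphi(\theta)=\mathbb E\,e(\theta X_1')$. Then $|\varphi(\theta)|<1$ for $\theta\notin\mathbb Z$.

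Norms on finite groups refer to the uniform probability measure. Call $\lambda\in(0,1)$ *admissible* if, with $r=2/(1+\lambda)$,
$$\|\mathbb E F(\cdot+X_1')\|_2\le\|F\|_r\qquad\text{for all }F:\mathbb Z/b\mathbb Z\to[0,\infty).\tag{2}$$
The next two lemmas are forms of the known $L^p$-improving property of Cantor measures [O, BJJ]. We include proofs.

**Lemma 1.** *An admissible $\lambda$ exists. If $b=3$ and $p=(\frac12,0,\frac12)$, then $\lambda=\log_2(3/2)$ is admissible.*

*Proof.* Normalise $F$ to have mean $1$, so that $F\le b$. Put $V=\operatorname{Var}F$ and $\rho=\max_{0<k<b}|\varphi(k/b)|<1$. By Parseval, the square of the left side of (2) is at most $\|F\|_2^2-(1-\rho^2)V$.

Write $\operatorname{Ent}G=\mathbb E[G\log(G/\mathbb EG)]$, which is at most $\operatorname{Var}G/\mathbb EG$. For $1\le s\le2$,
$$\frac{d}{ds}\|F\|_s^2=\frac{2\|F\|_s^2\operatorname{Ent}(F^s)}{s^2\,\mathbb EF^s}\le2b\operatorname{Var}(F^s)\le8b^3V.$$
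Hence (2) holds with $r=2-(1-\rho^2)/(8b^3)$.

In the special case we have $3^r=4$, and (2) reads
$$\frac{(x+y+z)^2+x^2+y^2+z^2}{12}\le\Big(\frac{x^r+y^r+z^r}3\Big)^{2/r}.$$
Maximise the left side subject to $x^r+y^r+z^r=1$. Since $r>1$, a maximiser has positive coordinates. By Lagrange multipliers, each coordinate solves the same equation $(x+y+z)+t=ct^{r-1}$. By strict concavity this has at most two solutions. It therefore suffices to treat $(t,1,1)$, that is, to show
$$H(t)=\frac2r\log\frac{t^r+2}3-\log\frac{t^2+2t+3}6\ge0.$$

The derivative $H'$ has the sign of $t^r-2t+3t^{r-1}-2$. By Descartes' rule, this has at most three positive zeros, counted with multiplicity. It vanishes at $1$ and $3$. Since $H(1)=H(3)=0$, it also vanishes between them. Its successive signs are thus $-,+,-,+$, and so $H\ge0$. ∎

Fix an admissible $\lambda$. For $L\ge1$, let $Z=\sum_{t=0}^{L-1}X'_{t+1}b^t$.

**Lemma 2.** *For $F:\mathbb Z/b^L\mathbb Z\to[0,\infty)$ we have $\|\mathbb EF(\cdot+Z)\|_2\le\|F\|_r$.*

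*Proof.* By duality we must show $\mathbb E[G(u)F(u+Z)]\le\|G\|_2\|F\|_r$ for $G\ge0$, where $u$ is uniform and independent of $Z$. We use induction on $L$, the case $L=1$ being (2).

Condition on the units digits of $u$ and $Z$. This fixes the units digits $u_0$ of $u$ and $v_0$ of $u+Z$. It also fixes the carry, which only translates the remaining variable. By induction, the conditional expectation is at most
$$\|G(u_0+b\,\cdot)\|_2\,\|F(v_0+b\,\cdot)\|_r.$$
Now average, and apply the case $L=1$ to these functions of $u_0$ and $v_0$. ∎

For $\theta_1,\dots,\theta_k\in\mathbb T$, define commuting averaging operators on $L^2(\mathbb T)$ by
$$T_if(x)=\mathbb Ef(x+Z\theta_i),\qquad U_if(x)=b^{-L}\sum_{0\le z<b^L}f(x+z\theta_i),\qquad U_S=\prod_{i\in S}U_i.$$

**Lemma 3.** *Let $S\subset\{1,\dots,k\}$ contain each index independently with probability $\lambda$. For nonzero $f\ge0$ in $L^2(\mathbb T)$,*
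$$\log\|T_1\cdots T_kf\|_2\le k\log2+\mathbb E_S\log\|U_Sf\|_2.$$

*Proof.* First let $k=1$ and drop the index. Put $N=b^L$. For $x\in\mathbb T$, define a function on $\mathbb Z/N\mathbb Z$ by
$$F_x(u)=f(x+u\theta)+f(x+(u+N)\theta)\qquad(0\le u<N).$$
Since $f\ge0$, we have $Tf(x+u\theta)\le\mathbb EF_x(u+Z)$ for $0\le u<N$. Note that $1/r=(1-\lambda)/2+\lambda$. Translation invariance, Lemma 2 and two applications of Hölder's inequality give
$$\|Tf\|_2^2\le\int\|F_x\|_r^2\,dx\le\Big(\int\|F_x\|_2^2\,dx\Big)^{1-\lambda}\Big(\int\|F_x\|_1^2\,dx\Big)^{\lambda}.$$
The first integral on the right is at most $4\|f\|_2^2$. The second is at most $4\|Uf\|_2^2$, because $\|F_x\|_1=Uf(x)+Uf(x+N\theta)$. Thus
$$\|Tf\|_2\le2\|f\|_2^{1-\lambda}\|Uf\|_2^\lambda.$$
For general $k$, this gives
$$\|T_1\cdots T_kf\|_2\le2\|T_2\cdots T_kf\|_2^{1-\lambda}\|T_2\cdots T_kU_1f\|_2^\lambda,$$
and the lemma follows by induction. ∎

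## 3. The arithmetic input

For a nonzero integer $x$, let $x^*$ be its largest positive divisor coprime to $ab$. We use the following consequence of the $p$-adic Subspace Theorem.

**Theorem (Evertse [E, Theorem 2]).** *Let $v$ be $\infty$ or a prime dividing $ab$. Let $s\ge0$ and $\varepsilon>0$. There is $C>0$ such that*
$$|x_0+\dots+x_s|_v\prod_{i=0}^sx_i^*\ \ge\ C\,\max_i|x_i|_v\,\big(\max_i|x_i|\big)^{-\varepsilon}\tag{3}$$
*for all integers $x_0,\dots,x_s$ having no vanishing nonempty subsum.*

Any nonzero sum can be put in this form by deleting a maximal vanishing subsum.

In Sections 3–6, $a$ and $b$ are multiplicatively independent. For positive integers $n,M$ we write
$$q=a^n,\qquad\delta=qb^{-M}=b^{-m}.$$
Digits of $x$ beyond position $M$ change $qx$ by at most $\delta$.

**Lemma 4.** *There are $\beta\in[0,1)$ and $\sigma\in(0,1]$, depending only on $a,b$, with the following property. Fix $R\geq1$, let $M$ be sufficiently large, and put $L=\lfloor M/R\rfloor$. Suppose that $(s+1)L\le m\le\sigma M$ and*
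$$z=\sum_{i=1}^sz_ib^{-j_i},\qquad z_i\in\mathbb Z,\quad|z_i|<b^L,\quad\beta M<j_i\le M-L.$$
*If $0<|z|<1$, then $\|qz\|>2\delta$. For coprime $a,b$, one may take $\beta=0$ and $\sigma=1$.*

*Proof.* We have $s\le2R$, and all the integers to which we apply (3) have absolute value at most $b^{4M}$. Taking $\varepsilon=1/(10R)$, we may therefore replace $C(\max|x_i|)^{-\varepsilon}$ by $b^{-L/2}$.

Suppose that $|qz-A|\le2\delta$ with $A\in\mathbb Z$. Then
$$w=-Ab^M+\sum_iqz_ib^{M-j_i}$$
satisfies $|w|\le2q$. Assume $w\ne0$, and delete a maximal vanishing subsum. If $-Ab^M$ is deleted, then $qb^L$ divides $w$, which is impossible. Otherwise, (3) with $v=\infty$ gives
$$|w|\,|A|\,b^{sL}\ge|A|\,b^{M-L/2}.$$
Hence $|w|\ge b^{M-m+L/2}=qb^{L/2}$, which is also impossible. So $w=0$, and $qz\in\mathbb Z$. If $a,b$ are coprime, this forces $z\in\mathbb Z$, a contradiction.

In general, there is a prime $\pi\mid b$ with
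$$\alpha:=\frac{v_\pi(a)\log b}{v_\pi(b)\log a}<1.$$
Indeed, suppose that $v_\pi(a)\ge v_\pi(b)\log_ba$ for every $\pi\mid b$. Multiplying by $\log\pi$ and summing forces equality throughout, so $\log_ba$ would be rational.

Put $P=\pi^{v_\pi(b)}$ and $\beta=(1+\alpha)/2$. Choose $\sigma\in(0,1]$ with $b^{2\sigma}<P^{\beta-\alpha}$. Since $qz\in\mathbb Z$ and $q\le b^M$, we have $|z|_\pi\le P^{\alpha M}$.

On the other hand, apply (3) with $v=\pi$ to $b^Mz=\sum z_ib^{M-j_i}$, after deleting a maximal vanishing subsum. A nonzero $z_i$ has $|z_i|_\pi\ge b^{-L}$. Therefore
$$|z|_\pi\ge b^{-sL-3L/2}P^{\beta M}\ge b^{-2\sigma M}P^{\beta M}>P^{\alpha M},$$
a contradiction. ∎

## 4. The main estimate and the upper bounds

For an interval $I$ of positions, put $P_I(y)=\mathbb P(\|qX_I-y\|\le\delta)$.

**Proposition 5.** *As $M\to\infty$, uniformly in $n$ with $2\le m\le\sigma M$ and in intervals $I\subset(\beta M,M]$,*
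$$\int_{\mathbb T}P_I(y)^2\,dy\le\delta\, b^{-\min(m,\lambda|I|)+o(M)},\tag{4}$$
$$\sup_yP_I(y)\le b^{-\min(m,\lambda|I|/2)+o(M)}.\tag{5}$$

*Proof.* Define $P_I'$ in the same way using the digits $X_j'$. For a suitable constant $y_0$,
$$P_I(y+y_0)\le\sum_{i=0}^{g-1}P_I'\big((y+i)/g\big).$$
Thus $\|P_I\|_2\le g\|P_I'\|_2$, and it suffices to prove (4) for $P_I'$.

Fix $R$ and put $L=\lfloor M/R\rfloor$. Choose $k$ disjoint blocks $(j_i-L,j_i]$ inside $I\cap[1,M-L]$, where $|I|/L-2\le k\le2R$. Let $\theta_i=qb^{-j_i}$, and let $f$ be the indicator function of $\{x:\|x\|\le\delta\}$. The function $x\mapsto P_I'(-x)$ is an average of translates of $T_1\cdots T_kf$. Hence $\|P_I'\|_2\le\|T_1\cdots T_kf\|_2$.

Put $s_0=\max(0,\lfloor m/L\rfloor-1)$. Given $S\subset\{1,\dots,k\}$, choose $S'\subset S$ of size $\min(|S|,s_0)$. By Lemma 4, the points
$$\sum_{i\in S'}z_i\theta_i\qquad(0\le z_i<b^L)$$
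are pairwise more than $2\delta$ apart in $\mathbb T$. So $U_{S'}f\le b^{-L|S'|}$ everywhere, and the same bound holds for $U_Sf$. Since $\int U_Sf=2\delta$,
$$\|U_Sf\|_2^2\le2\delta\,b^{-L\min(|S|,s_0)}.$$

For the random set in Lemma 3, we have $\mathbb E\big||S|-\lambda k\big|\le\sqrt k$. Consequently
$$L\,\mathbb E\min(|S|,s_0)\ge\min(\lambda|I|,m)-(2+\sqrt{2R})L.$$
Lemma 3 now gives, for $M$ large in terms of $R$,
$$\|P_I'\|_2^2\le2\cdot4^{2R}\,\delta\,b^{-\min(m,\lambda|I|)+(2+\sqrt{2R})M/R}.$$
As $R$ is arbitrary, (4) follows.

For (5), split $I$ into two intervals $I_1,I_2$ whose lengths differ by at most one. If $\|qX_I-y\|\le\delta$, then the set of $t\in\mathbb T$ satisfying both $\|qX_{I_1}-t\|\le\delta$ and $\|qX_{I_2}-(y-t)\|\le\delta$ has measure at least $\delta$. By independence,
$$\delta P_I(y)\le\int P_{I_1}(t)P_{I_2}(y-t)\,dt\le\|P_{I_1}\|_2\|P_{I_2}\|_2.$$
Now apply (4). ∎

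Define $\tau_0$ by
$$\frac{\tau_0}{1+\tau_0}=\min\Big(\sigma,\frac{\lambda(1-\beta)}2\Big).$$
For coprime bases this is $\tau_0=\lambda/(2-\lambda)$, and Lemma 1 gives the value stated in Theorem A.

Fix $0<\tau<\tau_0$, and for each $n$ take $M=\lceil(1+\tau)n\log_ba\rceil+3$. Then
$$8\delta\le a^{-\tau n}\le b^4\delta,\qquad m=\kappa M+O(1).$$
For $0\le j\le M$, the interval $(j,M]\cap(\beta M,M]$ has at least $(1-\beta)(M-j)$ positions. Condition on the other digits and apply (5). For every fixed $C$ we obtain, uniformly in $j$,
$$\sup_y\mathbb P\big(\|qX_{(j,M]}-y\|\le C\delta\big)\le b^{-\kappa(M-j)+o(M)}.\tag{6}$$

The case $j=0$ proves **Theorem B(1)**. Some word of length $M$ has probability at least $b^{-hM}$, so (6) also gives $\kappa\le h$. Since $\tau$ may be increased slightly, in fact $\kappa<h$.

**Upper bounds in Theorem B(2) and B(3).** Identify a word $x_1\dots x_M$ with the number $\sum x_jb^{-j}$. Call a word $w$ of length $M$ a *hit* if $\|qw-y_n\|\le(b^4+1)\delta$. Every point of $W_a(\tau,\mathbf y)$ begins with a hit for infinitely many $n$.

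If $p$ is uniform on $D$, each word in $D^M$ has probability $b^{-hM}$. By (6), at most $b^{(h-\kappa)M+o(M)}$ of these words are hits. This gives the counting bound in the introduction. The corresponding intervals have length $b^{-M}$, and for $s>h-\kappa$,
$$\sum_n b^{(h-\kappa-s)M+o(M)}<\infty.$$
Hence $\dim(K_{b,D}\cap W_a(\tau,\mathbf y))\le h-\kappa$.

For $E_b(p)$, fix a small $\varepsilon>0$. It suffices to count hits $w$ in which each digit $d$ occurs between $(p_d-\varepsilon)M$ and $(p_d+\varepsilon)M$ times. Replace every digit outside $\operatorname{supp}p$ by $d_0$. This writes $w=w'+v$, where $w'$ has probability at least $b^{-(h+O(\varepsilon))M}$. The number of possible $v$ is at most $b^{c(\varepsilon)M}$, with $c(\varepsilon)\to0$ as $\varepsilon\to0$. For each $v$, apply (6) with target $y_n-qv$. There are thus at most
$$b^{(h-\kappa+c(\varepsilon)+O(\varepsilon))M+o(M)}$$
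such hits. Covering as before and letting $\varepsilon\to0$ gives $\dim(E_b(p)\cap W_a(\tau,\mathbf y))\le h-\kappa$. ∎

## 5. The bound is attained on missing-digit sets

Let $p$ be uniform on $D$. Fix $\tau'\in(\tau,\tau_0)$, put $\kappa'=\tau'/(1+\tau')$, and fix $0<s<h-\kappa'$.

**Claim.** *For every word $c\in D^\ell$ and every sufficiently large $n$, there are a point $y_n$ and a random nonempty word $v$ over $D$, of fixed length, such that:*

- *each word of length $j\le |v|$ is a prefix of $v$ with probability at most $b^{-sj}$;*
- *every $x$ beginning with $cv$ satisfies $\|a^nx-y_n\|<a^{-\tau n}$.*

To prove this, define $M$ and $\delta$ using $\tau'$. Since $\int P_{(0,M]}=2\delta$, there is $y$ with $P_{(0,M]}(y)\ge\delta$. Let $\nu$ be the law of $X_1\dots X_M$ conditioned on $\|qX_{(0,M]}-y\|\le\delta$. By (6), the probability of a prefix $u$ satisfies
$$\nu[u]\le\delta^{-1}b^{-h|u|}b^{-\kappa'(M-|u|)+o(M)}=b^{-(h-\kappa')|u|+o(M)}.$$

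Among words with $\ell\le|u|\le M$, choose $u$ maximising $b^{s|u|}\nu[u]$. The maximum is at least $b^{-\ell}$, so $|u|=o(M)$. Let $v$ be the rest of a $\nu$-random word conditioned to begin with $u$. Maximality gives the first property.

If $x$ begins with $cv$, then, up to an error at most $b^{|u|-M}$, it equals $b^{|u|-\ell}$ times the number represented by $uv$, plus a constant independent of $v$. Hence $qx$ lies within $2\delta b^{|u|}$ of a fixed point $y_n\in\mathbb T$. This distance is $a^{-\tau'n+o(n)}$, which proves the claim.

Start with the empty word and repeatedly extend each word $c$ by its random word $v$. Only countably many words $c$ arise, so we can assign them distinct indices $n$ from any prescribed infinite set $\mathcal N$. This defines $y_n$ at those indices.

The resulting measure is carried by $K_{b,D}\cap W_a(\tau,\mathbf y)$. It gives every cylinder of length $j$ mass at most $b^{-sj}$. By the mass distribution principle, the set has dimension at least $s$.

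Carry this out for a sequence $(\tau',s)\to(\tau,h-\kappa)$, using disjoint sets $\mathcal N$. This gives a single $\mathbf y$ with dimension $h-\kappa$, and completes **Theorem B(3)**. ∎

## 6. The lower bound for every target

The bound (4) does not by itself show that a prescribed target is hit. We show that it is hit after changing $o(M)$ digits.

Return to the parameters $M,\delta$ associated with $\tau$. Fix $\eta\in(0,1/4)$ with $\kappa<\lambda(1-\eta)/2$. Put $\ell=\lfloor\eta M\rfloor$ and $I=(\ell,M]$.

**Lemma 6.** *For large $n$ and every $y$, there is a random word $(Y_j)_{j\in I}$ with the following properties. All error terms are uniform.*

1. *Always $\|qY_I-y\|\le4\delta$.*
2. *For every $j\in I$, each digit $d$ occurs $p_d(j-\ell)+o(M)$ times on $(\ell,j]$.*
3. *For every $j\in I$, each word on $(\ell,j]$ has probability at most $b^{-h(j-\ell)+\kappa j+o(M)}$.*

*Proof.* Split $I$ into consecutive intervals $I_1,I_2$, each having at least $m/\lambda$ positions in $(\beta M,M]$. Additional independent digits cannot increase the $L^2$ norm in (4). Therefore
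$$\int P_{I_i}^2\le B\delta^2\quad(i=1,2),\qquad\text{with }1\le B=b^{o(M)}.$$
Put $k=\lceil m\rceil$ and $w=\sqrt{2k\log(16bB)}$, so that $w=o(M)$. Choose integers $t=t(M)\to\infty$ with $tw=o(M)$.

*Step 1: typical words.* Let $\mathcal T_i$ be the event that both of the following hold:

- on every subinterval $J\subset I_i$, the number of occurrences of each digit $d$ is within $M^{2/3}$ of $p_d|J|$;
- at most $4M(\max_dp_d)^{t-1}$ subintervals of $I_i$ of length $t$ carry a constant word.

By Hoeffding's and Markov's inequalities, $\mathbb P(\mathcal T_i)\ge1/2$ for large $M$. Put
$$F_i(z)=\mathbb P(\mathcal T_i,\ \|qX_{I_i}-z\|\le\delta),$$
and define $F_i^+$ in the same way with radius $2\delta$. Then $\int F_i\ge\delta$ and $\int F_i^2\le B\delta^2$. By Cauchy–Schwarz, the set $\{F_i\ge\delta/2\}$ has measure at least $1/(4B)$.

*Step 2: a sparse correction.* Let $\Omega=\{0,\dots,b^k-1\}$. Since $1\le b^k\delta<b$, the points $u\delta$ with $u\in\Omega$ are $\delta$-dense in $\mathbb T$. It follows that each of
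$$\Omega_1=\{u\in\Omega:F_1^+(u\delta)\ge\delta/2\},\qquad\Omega_2=\{u\in\Omega:F_2^+(y-u\delta)\ge\delta/2\}$$
has at least $1/(8B\delta)$ elements. Each therefore has density at least $1/(8bB)$.

Identify $\Omega$ with $\{0,\dots,b-1\}^k$. By the bounded differences inequality [McD], two subsets of density at least $\alpha$ are at Hamming distance at most $\sqrt{2k\log(1/\alpha)}$. So at least half of the elements of $\Omega_1$ are within Hamming distance $w$ of $\Omega_2$.

The corresponding differences have the form $v=\sum_{i<k}v_ib^i$, with $|v_i|<b$ and at most $w$ nonzero $v_i$. There are $b^{o(M)}$ such integers. For one of them, which we now fix, at least $\delta^{-1}b^{-o(M)}$ elements $u\in\Omega_1$ satisfy $u+v\in\Omega_2$.

For each such $u$, the event
$$\mathcal T_1\cap\mathcal T_2\cap\{\|qX_{I_1}-u\delta\|\le2\delta\}\cap\{\|qX_{I_2}-y+(u+v)\delta\|\le2\delta\}$$
has probability at least $\delta^2/4$. Each outcome belongs to $O(1)$ of these events. All of them are contained in
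$$\mathcal E=\mathcal T_1\cap\mathcal T_2\cap\{\|q(X_I+vb^{-M})-y\|\le4\delta\}.$$
Hence
$$\mathbb P(\mathcal E)\ge b^{-\kappa M-o(M)}.\tag{7}$$

*Step 3: carries.* Condition on $\mathcal E$, and let $Y$ be the digit string of $X_I+vb^{-M}$. All carries in this addition lie in $\{-1,0,1\}$. The digit at position $j$ can change only if $vb^{-M}$ has a nonzero signed digit in $[j,j+t]$, or if $X_{j+1}=\dots=X_{j+t}$. By the choice of $t$ and the definition of $\mathcal T_i$, only $o(M)$ digits of $I$ change.

No carry leaves $I$. Such a carry would change every digit in $(\ell,M-k]$, and there are at least $M/4$ of these because $\kappa<1/2$. Thus $Y$ is a word on $I$ satisfying properties 1 and 2.

*Step 4: prefixes.* Prescribing $Y$ on $(\ell,j]$ confines $X_I$ to an interval of length $b^{-j}$. This leaves at most two possibilities for the digits of $X$ on $(\ell,j]$. Each possibility compatible with $\mathcal T_1\cap\mathcal T_2$ has unconditioned probability at most $b^{-h(j-\ell)+o(M)}$. Given those digits, (6) bounds the probability of $\mathcal E$ by $b^{-\kappa(M-j)+o(M)}$. Dividing by (7) gives property 3. ∎

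**Lower bound in Theorem B(2).** Choose $n_1<n_2<\cdots$ growing so quickly that the associated parameters satisfy $M_{i-1}<\ell_i$ and $M_1+\dots+M_{i-1}=o(M_i)$.

Construct a random number $x$ from left to right. Outside the intervals $(\ell_i,M_i]$, choose independent digits with law $p$. On $(\ell_i,M_i]$, use Lemma 6 with target
$$y=y_{n_i}-a^{n_i}\sum_{j\le\ell_i}x_jb^{-j}.$$
Then $\|a^{n_i}x-y_{n_i}\|\le5\delta_i<a^{-\tau n_i}$ for all $i$, so $x\in W_a(\tau,\mathbf y)$.

If $\ell_i<j\le\ell_{i+1}$, then $M_i\le j/\eta$. All errors from the first $i$ stages are therefore $o(j)$. Property 2 and the strong law of large numbers show that $x\in E_b(p)$ almost surely.

Similarly, property 3 and the strong law show that the law $\nu$ of $x$ almost surely satisfies
$$\nu[x_1\dots x_j]\le b^{-hj+\kappa\min(j,M_i)+o(j)}\le b^{-(h-\kappa)j+o(j)}.$$
Billingsley's lemma gives $\dim(E_b(p)\cap W_a(\tau,\mathbf y))\ge h-\kappa$. This completes the proofs of **Theorems B and A**. ∎

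## 7. Proof of Theorem C

This section does not use the Subspace Theorem. Let $a,b$ be coprime, and let $p$ be uniform on $D$. For a large constant $C$ and a large integer $N$, put
$$N'=\lfloor N\log_ba\rfloor,\qquad R=\lceil C\log N\rceil,\qquad L=\Big\lfloor\frac{N'}{10R^2}\Big\rfloor,\qquad Q=b^{L/4}.$$
Then $\log Q\asymp N/(\log N)^2$. Call $\theta$ *good* if $\|k\theta\|\ge b^{-2L}$ for all integers $1\le k\le Q$.

**Lemma 7.** *For large $N$, there are $n\in[N/2,N]$ and $R$ integers $j\in[0.6N',N']$, pairwise at least $2L$ apart, such that each $a^n/b^j$ is good.*

*Proof.* Divide the integers $N'-iL$, for $0\le i<4R^2$, into $2R$ consecutive groups of size $2R$. If every group contains a $j$ with $a^N/b^j$ good, take $n=N$ and use every second group.

Otherwise some group contains no such $j$. Let $j_0$ be its largest element, and put $\theta=a^N/b^{j_0}\ge1$. There are rationals $\xi_i$ with denominators at most $Q$ such that
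$$|b^{iL}\theta-\xi_i|<b^{-2L}\qquad(0\le i<2R).$$
Since $|b^L\xi_i-\xi_{i+1}|<2b^{-L}<Q^{-2}$, we have $\xi_i=b^{iL}\xi_0$ for all $i$. Also $\xi_0>0$.

Let $s\ge1$ be least such that the part of the denominator of $\xi_0/a^s$ coprime to $b$ exceeds $Q$. This part is at most $aQ$, and it is the same for every $\xi_i/a^s$. The remaining part of the denominator of $\xi_i/a^s$ divides the denominator of $\xi_i$. So each $\xi_i/a^s$ has denominator in $(Q,aQ^2]$. For $1\le k\le Q$, it follows that
$$\|kb^{iL}\theta/a^s\|\ge\frac1{aQ^2}-Qb^{-2L}\ge b^{-2L}.$$
Take $n=N-s$ and $j=j_0-iL$ with $i$ even.

It remains to bound $s$. The numerator of $\xi_0$ is at most $2\theta Q$. Minimality of $s$ therefore gives $a^{s-1}\le2\theta Q^2\le a^{0.4N+o(N)}$. Hence $n\ge N/2$. ∎

Fix this $n$. Let $q=a^n$, let $\theta_1,\dots,\theta_R$ be the good numbers from Lemma 7, and let $I=(N'/2,2N']$. The blocks $(j-2L,j]$ are disjoint and lie in $I$. Put $\Phi(x)=\prod_{t=0}^{2L-1}|\varphi(b^tx)|$. By independence and Hölder's inequality,
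$$\sum_{1\le k\le Q}|\mathbb E\,e(kqX_I')|\le\sum_{1\le k\le Q}\prod_{i=1}^R\Phi(k\theta_i)\le\max_i\sum_{1\le k\le Q}\Phi(k\theta_i)^R.\tag{8}$$

We estimate this by an Erdős–Kahane type coding. Let $\langle x\rangle\in[-\frac12,\frac12)$ represent $x$ modulo one. Associate to $x$ the integers
$$c_t=b\langle b^tx\rangle-\langle b^{t+1}x\rangle\in[-b,b]\qquad(0\le t<2L).$$
They satisfy
$$\langle x\rangle=\sum_{t<2L}c_tb^{-t-1}+b^{-2L}\langle b^{2L}x\rangle,$$
so two points with the same code are less than $b^{-2L}$ apart. As $\theta_i$ is good, the points $k\theta_i$ with $1\le k\le Q$ have distinct nonzero codes.

If $c_t\ne0$, then $\|b^tx\|\ge1/(2b)$, and so $|\varphi(b^tx)|\le\rho$ for a constant $\rho<1$. Once $C$ is large enough, (8) is therefore at most
$$(1+2b\rho^R)^{2L}-1\le\tfrac1{10}.$$

The Erdős–Turán inequality, in the form of [Mo, Chapter 1, Theorem 1], gives for every probability measure $\nu$ on $\mathbb T$ and every arc $J$
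$$\nu(J)\ge|J|-\frac1Q-2\Big(|J|+\frac1Q\Big)\sum_{1\le k\le Q}|\widehat\nu(k)|.$$
Thus $qX_I'$ lies in any given arc of length $4/Q$ with probability at least $1/Q$. Returning to the original digits,
$$\mathbb P(\|qX_I-y\|\le2g/Q)\ge1/Q\qquad\text{for every }y.\tag{9}$$

Now take a rapidly increasing sequence $N_i$, with associated $n_i,I_i,Q_i$. Choose digits independently and uniformly from $D$, except that on $I_i$ we condition on the event in (9). The target there is $y_{n_i}$ minus the contribution of the earlier digits to $a^{n_i}x$. Later digits contribute at most $a^{n_i}b^{-2N_i'}\le1/Q_i$.

The resulting point $x$ lies in $K_{b,D}$. For a sufficiently small $c>0$, independent of $\mathbf y$, it satisfies
$$\|a^{n_i}x-y_{n_i}\|\le\frac{2g+1}{Q_i}<\exp\big(-cn_i/(\log n_i)^2\big)\qquad\text{for all }i.$$
By (9), every cylinder of length $j$ has probability at most
$$|D|^{-j}\prod_{i:\,N_i'/2<j}Q_i=|D|^{-j}b^{o(j)}.$$
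The mass distribution principle gives dimension at least $\log_b|D|=\dim K_{b,D}$. ∎
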